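\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

\title[Critical exponents of $\Lambda(p)$-sets below $2$]{$\Lambda(p)$-sets with any critical exponent between $1$ and $2$, and strips of general Dirichlet series}
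\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $1<p_0\le 2$ we construct a set of integers that is a $\Lambda(q)$-set if and only if $q<p_0$. Hence Rudin's classes $\Lambda(p)$, $1\le p\le 2$, are pairwise distinct. The construction rests on a selection theorem for exponents below $2$. It also yields frequencies $\lambda$ for which the Hardy spaces $\hh_p(\lambda)$ of general Dirichlet series are hypercontractive exactly up to a prescribed exponent in $(1,2]$. In addition, we determine all functions that occur as the width $S_p(\lambda)$ of the strip of absolute convergence, which settles a question left open by Carando, Defant, Marceca, Schoolmann and Sevilla-Peris.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\lambda=(\lambda_n)$ be a \emph{frequency}, so that $0\le\lambda_1<\lambda_2<\dots$ and $\lambda_n\to\infty$. For $1\le p<\infty$, the \emph{Hardy space} $\hh_p(\lambda)$ of general Dirichlet series is obtained by completing the finite sums $D=\sum a_ne^{-\lambda_ns}$ under the norm
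\begin{equation}\label{norm}
\|D\|_p=\lim_{T\to\infty}\Big(\frac1{2T}\int_{-T}^T|D(it)|^p\,dt\Big)^{1/p}
\end{equation}
(see \cite{DS}). The translation $\tau_\sigma$ multiplies $a_n$ by $e^{-\lambda_n\sigma}$. Continuing work of Bayart \cite{Ba}, Carando, Defant, Marceca, Schoolmann and Sevilla-Peris \cite{CDMSS} measured its smoothing effect through the numbers
\begin{align*}
T_{q,p}(\lambda)&=\inf\{\sigma>0:\ \tau_\sigma:\hh_p(\lambda)\to\hh_q(\lambda)\text{ is bounded}\},\\
S_p(\lambda)&=\inf\Big\{\sigma:\ \sup_{\|D\|_p\le1}\sum|a_n|e^{-\lambda_n\sigma}<\infty\Big\}.
\end{align*}

These numbers are tied to the theory of thin sets. If $A$ is a set of characters of a compact abelian group and $0<p<q\le\infty$, let $\Lambda_{q,p}(A)\in[1,\infty]$ be the least constant such that
\[
\|f\|_q\le\Lambda_{q,p}(A)\|f\|_p
\]
for all trigonometric polynomials $f$ with spectrum in $A$. For sets of real numbers we use the norms \eqref{norm}. Following Rudin \cite{Ru}, $A$ is a \emph{$\Lambda(q)$-set} when this constant is finite, a property that does not depend on $p<q$. By \cite[Lemma~1.11]{CDMSS}, for $1\le p<q$,
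\begin{equation}\label{Tformula}
T_{q,p}(\lambda)=\limsup_{j\to\infty}\frac1j\log\Lambda_{q,p}\big(\lambda\cap[j,j+1)\big).
\end{equation}
This paper is about exponents between $1$ and $2$, where we pursue three goals.

The first is to find the exponents at which the $\Lambda(q)$ property can stop. Rudin asked whether the classes $\Lambda(q)$ are different from each other. He found sets that are $\Lambda(q)$ exactly for $q\le p_0$ when $p_0\ge4$ is an even integer, and Bourgain \cite{Bo} did so for every $p_0>2$. Other proofs of Bourgain's theorem are given in \cite{Ta,BIK}. Below $2$ the situation is different. Bachelis and Ebenstein \cite{BE} proved that a $\Lambda(p)$-set with $1\le p<2$ is always a $\Lambda(p+\varepsilon)$-set for some $\varepsilon>0$ (see also Hare \cite{Ha}). So, if a $\Lambda(1)$-set is not a $\Lambda(2)$-set, its exponents form an open interval $(0,p_0)$ with $1<p_0\le2$. Their theorem does not say which $p_0$ occur, and we know of no example in the literature that separates two of the classes with $1<p<q<2$. We refer to \cite{Bo2} for a survey of these problems. Our main result is that every $p_0$ occurs.

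\begin{theorem}\label{main}
For every $1<p_0\le2$ there is a set $E\subseteq\N$ that is a $\Lambda(q)$-set if and only if $q<p_0$.
\end{theorem}

In particular, whenever $1\le p<q\le2$ there is a $\Lambda(p)$-set of integers that is not a $\Lambda(q)$-set. There is also a set that is $\Lambda(q)$ for all $q<2$ without being $\Lambda(2)$. Our method does not reach critical exponents $p_0\le1$.

The second goal is the corresponding statement for hypercontractivity. If $T_{q,p}(\lambda)=0$ for one pair $p<q$ with $q\ge2$, then $T_{2,1}(\lambda)=0$ \cite[Remark~1.8]{CDMSS}. On the other hand, Bourgain's sets give frequencies for which $T_{q,2}(\lambda)$ vanishes only up to a given exponent larger than $2$ \cite[Example~2.2]{CDMSS}. We show that hypercontractivity can also stop anywhere in $(1,2]$, so the condition $q\ge2$ above cannot be relaxed. Write $L(\lambda)=\limsup_n(\log n)/\lambda_n$.

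\begin{theorem}\label{hyper}
For every $1<p_0\le2$ there is a frequency $\lambda$ with $L(\lambda)<\infty$ such that, for $1<q<\infty$,
\begin{enumerate}[(a)]
\item $\hh_q(\lambda)=\hh_1(\lambda)$ if and only if $q<p_0$;
\item $T_{q,1}(\lambda)=0$ if and only if $q\le p_0$.
\end{enumerate}
\end{theorem}

The third goal is to describe the strips. The function $p\mapsto S_p(\lambda)$ is clearly non-increasing. By \cite[Theorem~1.7]{CDMSS}, it equals $L(\lambda)/2$ on $[2,\infty)$, and $pS_p(\lambda)$ is non-decreasing on $[1,2]$. The frequencies for which it is computed in \cite{Ba,CDMSS} all satisfy
\begin{equation}\label{old}
S_p(\lambda)=\frac{L(\lambda)}2\max\Big\{1,\frac{p_0}p\Big\}
\end{equation}
for some $1\le p_0\le2$, and it is left open after \cite[Proposition~1.10]{CDMSS} whether anything else can happen. In fact, the two monotonicity properties are the only restrictions.

\begin{theorem}\label{strips}
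For a function $\phi:[1,2]\to[0,\infty)$ the following are equivalent:
\begin{enumerate}[(i)]
\item there is a frequency $\lambda$ with $S_p(\lambda)=\phi(p)$ for all $1\le p\le2$;
\item $\phi(p)$ is non-increasing and $p\,\phi(p)$ is non-decreasing.
\end{enumerate}
\end{theorem}

We finish the introduction with our main tool, a selection theorem for subsets of the cube $\{0,1\}^k\subseteq\Z^k$, regarded as sets of characters of $\T^k$. It makes the constants bounded up to an exponent $p$, and almost preserves them from a slightly larger exponent $q$ on.

\begin{theorem}\label{selection}
Let $1<p<q\le2$ and $\varepsilon>0$. There is $M=M(p,q,\varepsilon)$ such that, for every $k\in\N$, every non-empty $A\subseteq\{0,1\}^k$ and every $r>q$, some non-empty $A'\subseteq A$ satisfies
\[
\Lambda_{p,1}(A')\le M\qquad\text{and}\qquad\Lambda_{r,q}(A')\ge e^{-\varepsilon k}\Lambda_{r,q}(A).
\]
\end{theorem}

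The proof has two parts. In the first we work in $\F_Q^d$ and delete a few characters, according to their restrictions to a family of small subspaces. The deletion hardly affects $L_q$-norms, yet what remains has a $\Lambda_{p,1}$ constant that is polynomial in $d$ when $Q$ is polynomial in $d$. The second part removes this loss. It is a localization principle: under a congruence condition, bounds of this size on the neighbourhoods of an expander graph imply a bound on $\T^k$ that does not depend on $k$.

Some earlier work is close in spirit. Dense sets of characters on which the $L_1$ and $L_2$ norms agree up to logarithmic factors are found by independent sampling in \cite{GMPT}. Subspaces of $\R^n$ with small distortion are built from local constraints along expanders by Guruswami, Lee and Razborov \cite{GLR}. Guruswami, Manohar and Mosheiff \cite{GMM} show that kernels of sparse random matrices can be well spread in $\ell_p$, for a given $p<2$, without being so in $\ell_2$. The subspaces in these last two papers need not be translation invariant, which is the main constraint here.

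\section{The examples}\label{examples}

For a finite non-empty set of characters $A$ and $1\le p<q\le\infty$, put
\[
\ell_{q,p}(A)=\frac{\log\Lambda_{q,p}(A)}{1/p-1/q}\,.
\]
By H\"older's inequality, $\log\|f\|_p$ is a convex function of $1/p$. Hence
\begin{equation}\label{mono}
\ell_{q,p}(A)\text{ is non-decreasing in each of $p$ and $q$.}
\end{equation}
Since $\Lambda_{\infty,2}(A)\le\sqrt{\#A}$, it follows that
\begin{equation}\label{nik}
\ell_{q,p}(A)\le\log\#A\qquad\text{for }1\le p<q\le2.
\end{equation}
The following finite sets are the blocks from which the examples in Theorems~\ref{main} and~\ref{hyper} are assembled.

\begin{example}\label{blocks}
Let $1<p_0\le2$. There are $c>0$ and non-empty sets $A_k\subseteq\{0,1\}^k$, $k\in\N$, such that
\begin{enumerate}[(a)]
\item $\sup_k\Lambda_{q,1}(A_k)<\infty$ for every $1<q<p_0$;
\item $\Lambda_{p_0,1}(A_k)\to\infty$ as $k\to\infty$;
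\item $\ell_{q,p_0}(A_k)\ge ck$ for every $q>p_0$ and every $k$.
\end{enumerate}

Fix $1<q_1<q_2<\dots$ tending to $p_0$. We start from $A_{k,1}=\{0,1\}^k$. As $\|1+z\|_{p_0}>\|1+z\|_{q_1}$, the polynomial $\prod_{j\le k}(1+z_j)$ shows that $\ell_{p_0,q_1}(A_{k,1})\ge2ck$ with $c>0$ independent of $k$. Given $A_{k,n}$, apply Theorem~\ref{selection} with
\[
(p,q,r)=(q_n,q_{n+1},p_0),\qquad\varepsilon=2^{-n}c\Big(\frac1{q_{n+1}}-\frac1{p_0}\Big).
\]
We get $A_{k,n+1}\subseteq A_{k,n}$ with $\Lambda_{q_n,1}(A_{k,n+1})\le M_n$, where $M_n$ does not depend on $k$. Moreover, by \eqref{mono},
\[
\ell_{p_0,q_{n+1}}(A_{k,n+1})\ge\ell_{p_0,q_{n+1}}(A_{k,n})-2^{-n}ck\ge\ell_{p_0,q_n}(A_{k,n})-2^{-n}ck.
\]
Therefore
\begin{equation}\label{slope}
\ell_{p_0,q_n}(A_{k,n})\ge ck\qquad\text{for all }k,n.
\end{equation}
Let $n(k)\to\infty$ so slowly that $k(1/q_{n(k)}-1/p_0)\to\infty$, and set $A_k=A_{k,n(k)}$. For fixed $n$ we have $A_k\subseteq A_{k,n+1}$ for all but finitely many $k$, which gives (a). Property (b) follows from \eqref{slope} and the choice of $n(k)$, and (c) follows from \eqref{slope} and \eqref{mono}. \qed
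\end{example}

Theorem~\ref{strips} provides many frequencies that violate \eqref{old}. We single out one family.

\begin{example}
For $1<t<2$ there is a frequency $\lambda$ with $L(\lambda)=1$ and
\[
S_p(\lambda)=\min\Big\{\frac1t,\frac1p\Big\},\qquad1\le p\le2.
\]
Indeed, this function satisfies (ii) in Theorem~\ref{strips}. The strip has the largest possible width $L(\lambda)/p$ for $t\le p\le2$, but it stops growing when $p$ falls below $t$. In particular, $S_p(\lambda)$ need not be convex in $1/p$, as an interpolation argument would predict. \qed
\end{example}

\section{The proofs}

After some preliminary lemmas, we prove the localization principle in Section~\ref{secloc}. In Section~\ref{secsel} we construct the dense sets in $\F_Q^d$ and deduce Theorem~\ref{selection}. Theorems~\ref{main} and~\ref{hyper} are proved in Section~\ref{seccrit}, and Theorem~\ref{strips} in Section~\ref{secstr}.

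\subsection{Preliminaries}

Integrals and norms on a compact group, or on a coset of a finite subgroup, refer to the invariant probability measure. We write $p'$ for the conjugate exponent of $p$, $U_Q\subseteq\T$ for the group of $Q$-th roots of unity, and $\Pi_B$ for the Fourier projection onto a set of characters $B$. A polynomial on $\T^k$ is \emph{multi-affine} if its spectrum lies in $\{0,1\}^k$.

We begin with two standard sampling estimates.

\begin{lemma}\label{sampling}
Let $f$ be multi-affine on $\T^d$ and $1\le r<\infty$.
\begin{enumerate}[(a)]
\item If $Q\ge2\pi d$, then $\frac12\|f\|_r\le\|f\|_{L_r(U_Q^d)}\le2\|f\|_r$.
\item If $N_1=1$ and $N_{m+1}=2^{m+3}N_m$, then
\[
\tfrac12\|f\|_r\le\|f(z^{N_1},\dots,z^{N_d})\|_{L_r(\T)}\le2\|f\|_r.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi(z)=a+bz$ and $x\in\T$. The nearest point map $\T\to xU_Q$ preserves measure and moves points by at most $\pi/Q$. Since $|b|\le\|\varphi\|_r$,
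\begin{equation}\label{affine}
\big|\|\varphi\|_{L_r(xU_Q)}-\|\varphi\|_r\big|\le\frac\pi Q\|\varphi\|_r.
\end{equation}
Applying this to one variable at a time gives (a). For (b), put $Q_m=2^{m+3}$, $f_d=f$ and
\[
f_m(z_1,\dots,z_m)=f_{m+1}(z_1,\dots,z_m,z_m^{Q_m}),\qquad1\le m<d.
\]
Then $f_{m+1}$ is affine in its $m$-th variable and $f_1(z)=f(z^{N_1},\dots,z^{N_d})$. The variable $z_m^{Q_m}$ is uniform on $\T$ and, conditionally on it, $z_m$ is uniform on a coset of $U_{Q_m}$. So \eqref{affine} gives $|\|f_m\|_r-\|f_{m+1}\|_r|\le\frac{\pi}{Q_m}\|f_{m+1}\|_r$. It remains to note that $\sum_m\pi/Q_m<1/2$.
\end{proof}

The next lemma estimates the cost of deleting characters at random.

\begin{lemma}\label{random}
Let $V$ be a finite subgroup of a compact abelian group $G$, let $R\subseteq\widehat V$, and put $c_R=\frac1{\#V}\sum_{\rho\in R}\overline\rho$. For $t$ uniformly distributed in $\widehat V$, let $B=\{\gamma\in\widehat G:\gamma|_V\in tR\}$. Then, for $1\le q\le2$ and every trigonometric polynomial $F$,
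\[
\E\|\Pi_BF\|_q^q\le\|F\|_q^q\sum_{v\in V}|c_R(v)|^q.
\]
\end{lemma}

\begin{proof}
Testing on characters shows that $\Pi_BF(x)=\sum_{v\in V}c_R(v)\overline{t(v)}F(x+v)$. By Jensen's inequality and Parseval's identity in $t$,
\[
\E|\Pi_BF(x)|^q\le\Big(\sum_v|c_R(v)F(x+v)|^2\Big)^{q/2}\le\sum_v|c_R(v)|^q|F(x+v)|^q.
\]
Now integrate in $x$.
\end{proof}

Given finite sets $A_j\subseteq\Z^{d_j}$, consider the polynomials
\begin{equation}\label{sum}
F=\sum_jw_jf_j(z^{(j)}),
\end{equation}
where $f_j$ has spectrum in $A_j$ and the variables $w_j\in\T$, $z^{(j)}\in\T^{d_j}$ are independent. We denote by $\bigsqcup_jA_j$ the set of characters of $\T^\infty$ that appear in them. Integrating $F$ against $\overline{w_j}$ shows that $\|f_j\|_r\le\|F\|_r$ for $r\ge1$. For $p<2$, a comparison of the $L_p$ and $L_1$ norms does not pass to sums of independent random variables in general. It does here because of translation invariance, which we exploit through random translates as in Stein's maximal principle \cite{St}.

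\begin{lemma}\label{glue}
Let $1<p\le2$. If $M=\sup_j\Lambda_{p,1}(A_j)<\infty$, then $\bigsqcup_jA_j$ is a $\Lambda(p)$-set.
\end{lemma}

\begin{proof}
For $1\le r\le2$ put $\Psi_r(\xi)=(1+|\xi|^2)^{r/2}-1$. Let $\xi_1,\dots,\xi_n$ be bounded independent random variables and $Y=(\sum|\xi_i|^2)^{1/2}$. We claim that
\begin{align}
\E Y^r&\le1+\sum_i\E\Psi_r(\xi_i),\label{g1}\\
\sum_i\E\Psi_r(\xi_i)&\le9\,\E Y^r\qquad\text{if }\E Y\le2.\label{g2}
\end{align}
The first inequality holds because $y\mapsto(1+y)^{r/2}-1$ is subadditive. For the second, let $Y_i=(\sum_{l\le i}|\xi_l|^2)^{1/2}$. The event $\{Y_{i-1}\le4\}$ is independent of $\xi_i$ and has probability at least $1/2$. On this event,
\[
\Psi_r(Y_i)-\Psi_r(Y_{i-1})=\frac r2\int_0^{|\xi_i|^2}(1+Y_{i-1}^2+y)^{r/2-1}\,dy\ge\frac{\Psi_r(\xi_i)}{\sqrt{17}}.
\]
Summing over $i$ and using $\Psi_r(Y)\le Y^r$ gives \eqref{g2}.

Suppose next that $\xi_i=f(x_i)$, where $f$ has spectrum in $A_j$ and the $x_i$ are independent and uniform in $\T^{d_j}$. With independent random signs $\epsilon_i$, let $X=\|\sum_i\epsilon_if(x_i\,\cdot)\|_1$. Then $\E X=\E|\sum\epsilon_i\xi_i|\le\E Y$. Omitting one summand changes $X$ by at most $\|f\|_1$, so the Efron--Stein inequality gives $\Var X\le n\|f\|_1^2\le(\E Y)^2$. The function $\sum_i\epsilon_if(x_i\,\cdot)$ has spectrum in $A_j$. Hence, by Khinchin's inequality,
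\begin{equation}\label{g3}
\|Y\|_p\le2\Big\|\sum_i\epsilon_i\xi_i\Big\|_p\le2M(\E X^p)^{1/p}\le3M\,\E Y.
\end{equation}

Finally, let $F\neq0$ be as in \eqref{sum} and $Y_F=(\sum|f_j|^2)^{1/2}$. Khinchin's inequality gives $\|F\|_p\le\|Y_F\|_p$ and $\|Y_F\|_1\le2\|F\|_1$. Normalize so that $\|Y_F\|_1=1/9$. By \eqref{g2}, the numbers $\delta_j=\E\Psi_1(f_j)$ have sum at most $1$. If $\delta_j>0$, take $n=\lfloor1/\delta_j\rfloor\ge1/(2\delta_j)$ independent copies of $f_j$. Their square function $Y$ satisfies $\E Y\le2$ by \eqref{g1}, and then $\|Y\|_p\le6M$ by \eqref{g3}. So \eqref{g2} yields $\E\Psi_p(f_j)\le18(6M)^p\delta_j$. Applying \eqref{g1} once more, $\|Y_F\|_p^p\le1+18(6M)^p$.
\end{proof}

The last lemma is the point where analyticity is used. It says that certain weights on the circle cannot be almost constant on the set that carries their mass, unless they are almost constant on the whole circle.

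\begin{lemma}\label{circle}
There is an absolute constant $C_0\ge1$ with the following property. Let $w\ge0$ be a continuous function on $\C$, not identically zero, such that $\log w$ is subharmonic and $w(z)=O(|z|^2)$ at infinity. Let $u=\sqrt w$ on $\T$. Then
\begin{equation}\label{c1}
\sum_{n\in\Z}|n|^{1/2}|\widehat u(n)|^2\le C_0\int_\T w,
\end{equation}
and, for all $b>0$ and $c\in\R$,
\begin{equation}\label{c2}
\sum_{n\ne0}|\widehat u(n)|^2\le\frac6b\int_\T w+4e^b\int_\T w\min\{1,|\log w-c|^2\}.
\end{equation}
\end{lemma}

\begin{proof}
The Riesz measure $\omega$ of $\psi=\log w$ has mass at most $2$. By Hadamard's representation (see \cite[Chapter~4]{HK}), after multiplying $w$ by a constant we have
\[
\psi(z)=\int_{|\zeta|\le1}\log|z-\zeta|\,d\omega(\zeta)+\int_{|\zeta|>1}\log|1-z/\zeta|\,d\omega(\zeta).
\]
On $\T$, each integrand has the form $\log|1-\alpha z|$ with $|\alpha|\le1$. So, on $\T$,
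\[
\int\psi=0,\qquad\psi\le\log4,\qquad|\widehat\psi(n)|\le1/|n|\quad(n\ne0).
\]
In particular $\int w\ge1$. The function $y\mapsto e^{y/2}$ is $1$-Lipschitz on $(-\infty,\log4]$. The left side of \eqref{c1} is comparable to
\[
\int_\T\int_\T\frac{|u(z)-u(z')|^2}{|z-z'|^{3/2}},
\]
so it is at most an absolute multiple of $\sum|n|^{1/2}|\widehat\psi(n)|^2\le\sum_{n\neq0}|n|^{-3/2}$. This proves \eqref{c1}.

With $c'=\min\{c,\log4\}$ we have $|u-e^{c'/2}|\le\min\{2,|\psi-c|\}$. Hence the left side of \eqref{c2} is at most $4\int\min\{1,|\psi-c|^2\}$. The set $\{\psi<-b\}$ has measure at most $(\log4)/b$, and outside this set $1\le e^bw$. This proves \eqref{c2}.
\end{proof}

\subsection{Localization}\label{secloc}

Consider a $d$-regular graph on $\{1,\dots,k\}$, and let $Z_i$ be the set of neighbours of $i$. We call it a \emph{$\theta$-expander} if
\begin{equation}\label{expander}
\sum_{j=1}^k\Big|\frac1d\sum_{i\in Z_j}v_i-\frac1k\sum_{i=1}^kv_i\Big|^2\le\theta^2\sum_{i=1}^kv_i^2\qquad\text{for all }v\in\R^k.
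\end{equation}
Friedman's theorem \cite{Fr} says that, for fixed $d$ and $\eta>0$, the non-trivial eigenvalues of a random $d$-regular graph on $k$ vertices have modulus at most $2\sqrt{d-1}+\eta$, with probability tending to $1$. So, for every even $d\ge4$ and all large $k$, there is a $d$-regular $(3/\sqrt d)$-expander on $k$ vertices.

\begin{proposition}\label{local}
For every $\varepsilon>0$ there is $\delta>0$ such that, for all large $k$, there are a prime $P\le e^{\varepsilon k}$ and a non-zero $a\in\F_P^k$ with the following property. Let $1<p<p_1\le2$, $M\ge e$ and
\[
m=\frac{\log M}{1/p-1/p_1},
\]
and consider a $\theta$-expander on $\{1,\dots,k\}$ with $\theta m\le\delta$. Suppose that $A\subseteq\{0,1\}^k$ satisfies
\begin{enumerate}[(i)]
\item $\gamma\cdot a\in\F_P$ takes the same value for all $\gamma\in A$;
\item $\Lambda_{p_1,1}(\{\gamma|_{Z_i}:\gamma\in A\})\le M$ for every $i$.
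\end{enumerate}
Then $\Lambda_{p,1}(A)\le2Me^m$.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of $\delta$, $P$ and $a$.} For $\beta>0$ let
\[
\Gamma=\Big\{\gamma\in\Z^k:\ \#\supp\gamma\le\beta k,\ \ \sum_j|\gamma_j|^{1/2}\le8C_0k\Big\}.
\]
For any $x>0$ and $0<y<1$,
\begin{align*}
\#\Gamma&\le\sum_{\gamma\in\Z^k}e^{x(8C_0k-\sum_j|\gamma_j|^{1/2})}\,y^{\#\supp\gamma-\beta k}\\
&=\Big(e^{8C_0x}\,y^{-\beta}\Big(1+y\sum_{n\ne0}e^{-x|n|^{1/2}}\Big)\Big)^k.
\end{align*}
Choosing first $x$, then $y$ and then $\beta$ small, we get $\#\Gamma\le e^{\varepsilon k/2}$ for all $k$. Next fix $b>0$ and $\delta>0$ with
\begin{equation}\label{delta}
\frac6b+16e^{b+2}\delta^2\le\frac\beta8.
\end{equation}
For large $k$ there is a prime $P$ with $\max\{e^{\varepsilon k/2},(8C_0k)^2\}<P\le e^{\varepsilon k}$. Every non-zero $\gamma\in\Gamma$ is non-zero modulo $P$, so it is orthogonal to a fraction $1/P$ of the vectors of $\F_P^k$. As in the Gilbert--Varshamov argument, we can therefore choose $a$ with
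\begin{equation}\label{GV}
\gamma\cdot a\ne0\qquad\text{for all }\gamma\in\Gamma\setminus\{0\}.
\end{equation}
For large $k$ the unit vectors lie in $\Gamma$, so $a\ne0$.

\smallskip
\emph{Step 2: a power mean of local averages.} Let $f$ have spectrum in $A$ and $\|f\|_p=1$. Put $\mu=|f|^p$, and let $\mu_i$ be the average of $\mu$ over the variables $(z_j)_{j\in Z_i}$. These functions are positive almost everywhere. With $d$ the degree of the graph, define
\[
g=\Big(\frac1k\sum_{i=1}^k\mu_i^{1/m}\Big)^m,\qquad g_j=\Big(\frac1d\sum_{i\in Z_j}\mu_i^{1/m}\Big)^m,\qquad\overline\mu=\frac1k\sum_{i=1}^k\mu_i.
\]
Note that $m\ge2$ and $\int\overline\mu=1$. Since $i\in Z_j$ if and only if $j\in Z_i$, the function $g_j$ does not depend on $z_j$.

Fix the variables outside $Z_i$. Then $\varphi=\mu/\mu_i$ is a probability density on $\T^{Z_i}$, and $\int\varphi^{p_1/p}\le M^{p_1}$ by (ii). Jensen's inequality gives
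\[
\int\varphi\log\varphi\le\frac p{p_1-p}\log\int\varphi^{p_1/p}\le m.
\]
Hence $\int_{\T^k}\mu\log(\mu/\mu_i)\le m$. As $g$ dominates the geometric mean of the $\mu_i$, Jensen's inequality for the density $\mu$ yields
\begin{equation}\label{mass}
\int g\ge\int\mu\exp\Big(\frac1k\sum_i\log\frac{\mu_i}\mu\Big)\ge e^{-m}.
\end{equation}

Now apply \eqref{expander} at each point of $\T^k$, with $v_i=\mu_i^{1/m}$. Since $2/m\le1$,
\[
\frac1k\sum_j\big|g_j^{1/m}-g^{1/m}\big|^2\le\theta^2\,\overline\mu^{\,2/m}.
\]
Divide by $g^{2/m}$ and integrate against the probability measure $\nu$ with density $g/\int g$. By Jensen's inequality and \eqref{mass},
\[
\frac1k\sum_j\int\big|(g_j/g)^{1/m}-1\big|^2d\nu\le\theta^2\Big(\int\frac{\overline\mu}g\,d\nu\Big)^{2/m}\le e^2\theta^2.
\]
We have $\min\{1,|t|\}\le2m|e^{t/m}-1|$ for all real $t$, and $\theta m\le\delta$. Therefore
\begin{equation}\label{close}
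\frac1k\sum_j\int\min\{1,|\log g-\log g_j|^2\}\,d\nu\le4e^2\delta^2.
\end{equation}

\smallskip
\emph{Step 3: the spectrum of $\sqrt g$.} Fix $j$, keep the other variables fixed in $\T$, and let $z_j$ range over $\C$. Then $|f|^p$ is log-subharmonic in $z_j$ and is $O(|z_j|^p)$. Sums, averages and positive powers of log-subharmonic functions are log-subharmonic, and $\mu_i$ is constant in $z_j$ when $j\in Z_i$. So $g$ is log-subharmonic in $z_j$ and is $O(|z_j|^p)$. For almost every choice of the other variables, Lemma~\ref{circle} thus applies with $w=g$ and $c=\log g_j$.

Let $u=\sqrt g$, and let $\gamma$ be a random element of $\Z^k$ with distribution $|\widehat u(\gamma)|^2/\int g$. Integrate \eqref{c1} and \eqref{c2} over the other variables and sum over $j$. By Parseval's identity, \eqref{close} and \eqref{delta},
\[
\E\sum_j|\gamma_j|^{1/2}\le C_0k,\qquad\E\,\#\supp\gamma\le\frac{\beta k}8.
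\]
Markov's inequality gives $\PP(\gamma\in\Gamma)\ge3/4$.

By (i), $|f|$ is invariant under multiplication by $h=(e^{2\pi ia_j/P})_j\in\T^k$. The same is then true of each $\mu_i$, and hence of $u$. So $\gamma\cdot a=0$ almost surely, and \eqref{GV} gives $\PP(\gamma=0)\ge3/4$. Together with \eqref{mass}, this means that
\begin{equation}\label{flat}
\Big(\int\sqrt g\Big)^2\ge\frac34\int g\ge\frac34e^{-m}.
\end{equation}

Finally, $\sqrt g\le\frac1k\sum_i\sqrt{\mu_i}$ because $m\ge2$. By (ii), $\mu_i^{1/p}$ is at most $M$ times the average of $|f|$ over the variables in $Z_i$. Hence
\[
\int\sqrt{\mu_i}\le\Big(\int\mu_i^{1/p}\Big)^{p/2}\le(M\|f\|_1)^{p/2}.
\]
So \eqref{flat} gives $(M\|f\|_1)^p\ge\frac34e^{-m}$, and therefore $2Me^m\|f\|_1\ge1$.
\end{proof}

\subsection{Selection}\label{secsel}

We now produce sets that satisfy condition (ii) of Proposition~\ref{local}. The combinatorial input is a small family of subspaces along which every sparse set splits into almost transversal pieces. Its proof borrows three devices from the theory of randomness extractors: trying all ways of cutting a string into blocks \cite{NT}, hashing the blocks one after another with a single short seed (compare \cite{NZ}), and the vectors $(1,a,a^2,\dots)$ of \cite{AGHP}.

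\begin{lemma}\label{cover}
Let $K\ge1$, $d\ge2K$, and let $Q$ be a prime. There is a family $\VV$ of at most $d^KQ$ subspaces of $\F_Q^d$ of dimension $K$, possibly with repetitions, with the following property. Every $X\subseteq\F_Q^d$ with $\#X\le Q^{d-2K}$ is a union of sets $X_V$, $V\in\VV$, where $X_V$ meets each coset of $V$ in at most $(Kd)^K$ points.
\end{lemma}

\begin{proof}
We first treat a single block. Let $1\le b\le d$, and write $v(a)=(1,a,\dots,a^{b-1})$ for $a\in\F_Q$. We claim that every $W\subseteq\F_Q^b$ with $\#W\le Q^{b-1}$ has subsets $W_a$, $a\in\F_Q$, such that
\begin{itemize}
\item each line with direction $v(a)$ contains at most $Kd$ points of $W_a$;
\item each $y\in W$ is missing from fewer than $Q/K$ of the sets $W_a$.
\end{itemize}
For $y\in W'\subseteq W$, let $n_a(y,W')$ be the number of points of $W'$ on the line $y+\F_Qv(a)$. Then
\[
\sum_{y\in W'}n_a(y,W')=Q^{1-b}\sum_{\xi:\ \xi\cdot v(a)=0}\Big|\sum_{y\in W'}e^{2\pi i\xi\cdot y/Q}\Big|^2.
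\]
A non-zero $\xi$ satisfies $\xi\cdot v(a)=0$ for at most $b-1$ values of $a$. Averaging over $a$ and using Parseval's identity,
\[
\sum_{y\in W'}\E_an_a(y,W')\le Q^{1-b}(\#W')^2+(b-1)\#W'\le d\,\#W'.
\]
So every non-empty $W'\subseteq W$ contains a point $y$ with $\E_an_a(y,W')\le d$. Removing such points one at a time, we can order $W$ so that $\E_an_a(y,W_{\le y})\le d$ for all $y$, where $W_{\le y}$ is the initial segment ending at $y$. Put
\[
W_a=\{y\in W:\ n_a(y,W_{\le y})\le Kd\}.
\]
The first property follows by looking at the last point of $W_a$ on a line. The second is Markov's inequality. This proves the claim.

The family $\VV$ is indexed by $a\in\F_Q$ and by the sequences $\mathbf i=(0=i_0<i_1<\dots<i_K\le d)$. Let $I_l=\{i_{l-1}+1,\dots,i_l\}$, and let $v_l\in\F_Q^d$ have entries $1,a,a^2,\dots$ on $I_l$ and zeros elsewhere. The corresponding subspace $V$ is the span of $v_1,\dots,v_K$.

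Let $X$ be as in the statement. For $x\in X$ and $0\le i\le d$, let $\rho_i(x)$ be the density of $X$ among the vectors whose first $i$ coordinates agree with those of $x$. Then
\[
\rho_0\le Q^{-2K},\qquad\rho_i\le Q\rho_{i-1},\qquad\rho_d=1.
\]
Starting from $i_0=0$, let $i_l$ be the first index after $i_{l-1}$ with $\rho_{i_l}\ge Q\rho_{i_{l-1}}$. By minimality, $\rho_{i_l}\le Q^2\rho_{i_{l-1}}$. Inductively $\rho_{i_l}\le Q^{2l-2K}$, so $i_1,\dots,i_K$ all exist. Let $X_{\mathbf i}$ be the set of $x\in X$ that produce the sequence $\mathbf i$.

Fix $\mathbf i$. For $1\le l\le K$ and $w\in\F_Q^{i_{l-1}}$, let $W(l,w)$ be the set of blocks $x|_{I_l}$ of those $x\in X_{\mathbf i}$ that begin with $w$. Each such block occurs in a fraction at least $Q^{1-\#I_l}$ of the points of $X$ that begin with $w$. Hence $\#W(l,w)\le Q^{\#I_l-1}$, and the claim applies. For the subspace $V$ indexed by $a$ and $\mathbf i$, define
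\[
X_V=\big\{x\in X_{\mathbf i}:\ x|_{I_l}\in W\big(l,(x_1,\dots,x_{i_{l-1}})\big)_a\text{ for }l=1,\dots,K\big\}.
\]
For a given $x\in X_{\mathbf i}$, each of these $K$ conditions excludes fewer than $Q/K$ values of $a$. So the sets $X_V$ cover $X$. Finally, suppose that $y+c_1v_1+\dots+c_Kv_K\in X_V$, with $y$ fixed. The coefficients $c_1,\dots,c_{l-1}$ determine the first $i_{l-1}$ coordinates of this point, and then there are at most $Kd$ possibilities for $c_l$.
\end{proof}

In the next statement we identify $G=U_Q^d$ and its dual with $\F_Q^d$.

\begin{proposition}\label{dense}
Let $1<p<q\le2$. There are integers $K\ge4$ and $Q_0$ such that, for every $d\ge2K$ and every prime $Q\ge\max\{Q_0,d^K\}$, there is a random set $B$ of characters of $G$ with the following properties:
\begin{enumerate}[(a)]
\item $\Lambda_{p,1}(B)\le2Q^K$ for every outcome;
\item $\PP(\gamma\in B)$ does not depend on $\gamma$ and is at least $1-1/Q$;
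\item $\E\|\Pi_BF\|_q^q\le e^{1/Q}\|F\|_q^q$ for every $F:G\to\C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $r=(p+q)/2$, and choose $K$ with $K(1-p/r)=K(q/r-1)\ge4$. Let $\Delta=Q^K$ and $n=\lceil\Delta^{2/r'}\rceil$. Below, $C$ denotes constants that depend only on $p$.

Take independent uniform characters $\rho_1,\dots,\rho_n$ of $\F_Q^K$, and let $\kappa=\frac1n\sum_i\overline{\rho_i}$. Then $\kappa(0)=1$. For $v\ne0$ the variables $\rho_i(v)$ are independent, unimodular and centred, so $\E|\kappa(v)|^{p'}\le Cn^{-p'/2}$ by Hoeffding's inequality. We can therefore fix the $\rho_i$ so that
\begin{equation}\label{kappa}
\Big(\sum_{v\ne0}|\kappa(v)|^{p'}\Big)^{p/p'}\le C\Delta^{p/p'}n^{-p/2}\le C\Delta^{p/r-1}\le CQ^{-4}.
\end{equation}
The set $R=\{\rho_1,\dots,\rho_n\}$ has density $\eta\le2\Delta^{1-2/r}\le2Q^{-4}$. In the notation of Lemma~\ref{random}, $\sum_v|c_R(v)|^2=\eta$. By H\"older's inequality,
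\begin{equation}\label{cheap}
\sum_v|c_R(v)|^q\le\Delta^{1-q/2}\eta^{q/2}\le2\Delta^{1-q/r}\le2Q^{-4}.
\end{equation}

Let $\VV$ be the family from Lemma~\ref{cover}, so that $\#\VV\le Q^2$, and identify each $V\in\VV$ with $\F_Q^K$. Choose independent uniform $t_V\in\widehat V$ and put
\[
B=\{\gamma\in\widehat G:\ \gamma|_V\notin t_VR\text{ for all }V\in\VV\}.
\]
Then $\PP(\gamma\in B)=(1-\eta)^{\#\VV}\ge1-2Q^{-2}$, which gives (b). The complement of $R$ has kernel $1_{\{0\}}-c_R$, and $0\le c_R(0)\le1$. Applying Lemma~\ref{random} once for each $V$ and using \eqref{cheap}, we get
\[
\E\|\Pi_BF\|_q^q\le(1+2Q^{-4})^{Q^2}\|F\|_q^q,
\]
which gives (c).

To prove (a), let $f$ have spectrum in $B$ and $\|f\|_p=1$. For every $V\in\VV$ and $x\in G$, the definition of $B$ implies that
\[
\sum_{v\in V}\kappa(v)\overline{t_V(v)}f(x+v)=0.
\]
Isolating the term $v=0$, we obtain from H\"older's inequality and \eqref{kappa} that
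\begin{equation}\label{nopeak}
|f(x)|^p\le CQ^{-4}\sum_{y\in x+V}|f(y)|^p.
\end{equation}
The set $X=\{|f|^p>Q^{2K}\}$ has at most $Q^{d-2K}$ points. Decompose it by Lemma~\ref{cover}, and sum \eqref{nopeak} over $x\in X_V$ and $V\in\VV$. This gives
\[
\int_X|f|^p\le\#\VV\,(Kd)^K\,CQ^{-4}\le\frac{CK^K}Q\le\frac12,
\]
provided that $Q_0\ge2CK^K$. Therefore
\[
\frac12\le\int_{G\setminus X}|f|^p\le Q^{2K/p'}\|f\|_1\le Q^K\|f\|_1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{selection}]
Put $p_1=(p+q)/2$. Let $K,Q_0$ be given by Proposition~\ref{dense} for the pair $(p_1,q)$, and let $\delta$ be given by Proposition~\ref{local} for $\varepsilon/2$. For an even $d\ge2K$, take a prime $Q\in[d^K,2d^K]$ and set
\[
M_0=8Q^K,\qquad m=\frac{\log M_0}{1/p-1/p_1},\qquad\theta=\frac3{\sqrt d}.
\]
Since $m=O(\log d)$, we can fix $d$ so large that $\theta m\le\delta$ and $Q\ge\max\{Q_0,2\pi d,6/\varepsilon\}$. All these numbers depend only on $p$, $q$ and $\varepsilon$.

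For any bounded range of $k$ we can take $A'=A$ and enlarge $M$. So we may assume that $k$ is large enough to have $P$ and $a$ as in Proposition~\ref{local}, as well as a $d$-regular $\theta$-expander on $\{1,\dots,k\}$. Let $B_1,\dots,B_k$ be independent copies of the random set from Proposition~\ref{dense}, and let $t\in\F_P$ be uniform and independent of them. Define
\[
\Omega=\{\gamma\in\Z^k:\ \gamma\cdot a=t,\text{ and }\gamma|_{Z_i}\bmod Q\in B_i\text{ for all }i\}.
\]

Suppose that $f$ is a polynomial on $\T^{Z_i}$ with spectrum in $\{\gamma|_{Z_i}:\gamma\in A\cap\Omega\}$. It is multi-affine, and its restriction to $U_Q^d$ has spectrum in $B_i$. By Lemma~\ref{sampling}(a),
\[
\|f\|_{p_1}\le2\|f\|_{L_{p_1}(U_Q^d)}\le4Q^K\|f\|_{L_1(U_Q^d)}\le M_0\|f\|_1.
\]
Proposition~\ref{local} now shows that $\Lambda_{p,1}(A\cap\Omega)\le2M_0e^m$ for every outcome.

It remains to choose an outcome. Take $F\ne0$ with spectrum in $A$ and $\|F\|_r=\Lambda_{r,q}(A)\|F\|_q$. The probability $\vartheta=\PP(\gamma\in\Omega)$ does not depend on $\gamma$, so $\E\,\Pi_\Omega F=\vartheta F$, and
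\[
\vartheta\ge P^{-1}(1-1/Q)^k\ge e^{-\varepsilon k/2-2k/Q}.
\]
The projection $\Pi_\Omega$ is a product of $k+1$ independent projections. The one given by $\gamma\cdot a=t$ does not increase $\E\|\cdot\|_q^q$. This is Lemma~\ref{random}, with $V$ the group of order $P$ generated by $(e^{2\pi ia_j/P})_j$ and with $R$ a single character. The one given by $B_i$ acts as $\Pi_{B_i}$ on each coset of $U_Q^{Z_i}$ in $\T^k$, so it increases $\E\|\cdot\|_q^q$ by a factor at most $e^{1/Q}$. Hence $\E\|\Pi_\Omega F\|_q\le e^{k/Q}\|F\|_q$. Among the non-empty outcomes of $A\cap\Omega$, let $A'$ have the largest $\Lambda_{r,q}$ constant. Then
\[
\vartheta\|F\|_r\le\E\|\Pi_\Omega F\|_r\le\Lambda_{r,q}(A')\,\E\|\Pi_\Omega F\|_q\le\Lambda_{r,q}(A')\,e^{k/Q}\|F\|_q.
\]
As $3/Q\le\varepsilon/2$, we conclude that $\Lambda_{r,q}(A')\ge e^{-\varepsilon k}\Lambda_{r,q}(A)$.
\end{proof}

\subsection{Critical exponents}\label{seccrit}

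Let $A_k$ be the sets from Example~\ref{blocks}, and let $A=\bigsqcup_kA_k$. By Lemma~\ref{glue} and properties (a) and (b) of that example, for $q>1$,
\begin{equation}\label{critical}
\Lambda_{q,1}(A)<\infty\quad\text{if and only if}\quad q<p_0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
List the variables in \eqref{sum} in a single sequence. Then $A$ consists of non-zero, finitely supported sequences of zeros and ones. With $N_m$ as in Lemma~\ref{sampling}(b), the map $\gamma\mapsto\sum_m\gamma_mN_m$ is injective on $A$. Let $E\subseteq\N$ be its image. That lemma gives
\[
\tfrac14\Lambda_{q,1}(A)\le\Lambda_{q,1}(E)\le4\Lambda_{q,1}(A),\qquad1<q<\infty.
\]
So the result follows from \eqref{critical}. The exponents $q\le1$ are included because the $\Lambda(q)$ property passes to smaller exponents.
\end{proof}

To obtain frequencies we use the following construction. Let $J\subseteq\N$ be infinite, and let $A_j\subseteq\N_0^{d_j}$, $j\in J$, be finite and non-empty. Choose positive numbers $b_{j,i}$, for $j\in J$ and $0\le i\le d_j$, that are linearly independent over $\mathbb Q$ and satisfy
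\[
b_{j,0}+\sum_{i=1}^{d_j}\gamma_ib_{j,i}\in[j,j+1)\qquad\text{for all }j\in J,\ \gamma\in A_j.
\]
These sums form a frequency $\lambda$, which we call a \emph{frequency with blocks $A_j$}. By the Kronecker--Weyl theorem, the norm \eqref{norm} of a $\lambda$-Dirichlet polynomial equals the $L_p$-norm of the polynomial \eqref{sum} with the same coefficients.

\begin{proof}[Proof of Theorem~\ref{hyper}]
Let $\lambda$ be a frequency whose blocks are the sets $A_k$ of Example~\ref{blocks}. Since $\#A_k\le2^k$, we have $L(\lambda)\le\log2$. By the open mapping theorem, $\hh_q(\lambda)=\hh_1(\lambda)$ if and only if the two norms are equivalent on polynomials. So (a) follows from \eqref{critical}.

By \eqref{Tformula}, $T_{q,1}(\lambda)=\limsup_k\frac1k\log\Lambda_{q,1}(A_k)$. For $q>p_0$, Example~\ref{blocks}(c) shows that this is at least $c(1/p_0-1/q)>0$. For $1<r<p_0$, \eqref{nik} gives
\[
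\Lambda_{p_0,1}(A_k)\le2^{k(1/r-1/p_0)}\Lambda_{r,1}(A_k).
\]
By Example~\ref{blocks}(a), $T_{p_0,1}(\lambda)\le(1/r-1/p_0)\log2$. Letting $r\to p_0$ gives $T_{p_0,1}(\lambda)=0$, and (b) follows.
\end{proof}

\subsection{Strips}\label{secstr}

For a finite non-empty $A\subseteq\Z^d$, let $\Sigma_r(A)\ge1$ be the least constant such that
\[
\sum_\gamma|\widehat f(\gamma)|\le\Sigma_r(A)\|f\|_r
\]
for all $f$ with spectrum in $A$. If $\lambda$ is a frequency with blocks $A_j$, $j\in J$, then
\begin{equation}\label{Sformula}
S_r(\lambda)=\limsup_{j\in J,\ j\to\infty}\frac1j\log\Sigma_r(A_j).
\end{equation}
Indeed, testing on one block at a time shows that $S_r(\lambda)$ is at least the right side. Conversely, $\|f_j\|_r\le\|F\|_r$ in \eqref{sum}, so for $\sigma\ge0$,
\[
\sum_n|a_n|e^{-\lambda_n\sigma}\le\|D\|_r\sum_{j\in J}e^{-j\sigma}\Sigma_r(A_j).
\]

\begin{lemma}\label{corner}
Let $1<t<2$ and $\varepsilon>0$. There is $d\in\N$ such that, for arbitrarily large $N$, some finite set $A\subseteq\N_0^d$ satisfies
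\[
\Big|\frac{\log\Sigma_r(A)}{\log N}-\min\Big\{\frac1t,\frac1r\Big\}\Big|\le\varepsilon\qquad\text{for all }1\le r\le2.
\]
\end{lemma}

\begin{proof}
Choose $1<p<t<q\le2$ with $1/p-1/q<\varepsilon/3$. Let $K$ be given by Proposition~\ref{dense}, and fix $d\ge2K$ with $K/d<\varepsilon/3$. Let $Q$ be a large prime, $G=U_Q^d$ and $N=Q^d$. The sum $F$ of all characters of $G$ has norm $\|F\|_q=N^{1/q'}$. By Markov's inequality, the random set $B$ of that proposition satisfies
\[
\PP\big(\|\Pi_BF\|_q>4N^{1/q'}\big)\le\frac12,\qquad\PP\Big(\#B<\frac N2\Big)\le\frac2Q<\frac12.
\]
Fix an outcome for which neither event occurs. Let $A\subseteq\{0,\dots,Q-1\}^d$ be the set of representatives of $B$.

For the upper bound, let $f$ have spectrum in $A$. For each $z\in\T^d$, the function $x\mapsto f(zx)$ on $G$ has spectrum in $B$, and its coefficients have the same moduli as those of $f$. By H\"older's inequality, the Hausdorff--Young inequality and Proposition~\ref{dense}(a),
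\[
\sum_\gamma|\widehat f(\gamma)|\le N^{1/p}\|f\|_{L_p(zG)}\le2Q^KN^{1/p}\|f\|_{L_1(zG)}.
\]
Integrating in $z$ gives $\Sigma_r(A)\le\Sigma_1(A)\le2N^{K/d+1/p}$. The same two inequalities on $\T^d$ give $\Sigma_r(A)\le N^{1/r}$. Thus
\begin{equation}\label{up}
\Sigma_r(A)\le2N^{K/d+\min\{1/p,1/r\}}.
\end{equation}

For the lower bound, take $f=\sum_{\gamma\in A}z^\gamma$, whose restriction to $G$ is $\Pi_BF$. We have
\[
f(z)=\frac1N\sum_{x\in G}f(x)\,\mathcal D(zx^{-1}),\qquad\mathcal D(z)=\prod_{j=1}^d(1+z_j+\dots+z_j^{Q-1}).
\]
By the usual estimate for the Dirichlet kernel, the mean of $|\mathcal D|$ over any coset of $G$, and hence over $\T^d$, is at most $H=(C\log Q)^d$, with $C$ absolute. Schur's test gives
\[
\|f\|_q\le H\|f\|_{L_q(G)}\le4HN^{1/q'}.
\]
This also bounds $\|f\|_r$ for $r\le q$. For $r\ge q$ we use $\|f\|_\infty\le N$ to get $\|f\|_r\le4HN^{1/r'}$. Since $\sum|\widehat f(\gamma)|\ge N/2$,
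\begin{equation}\label{down}
\Sigma_r(A)\ge\frac1{8H}N^{\min\{1/q,1/r\}}.
\end{equation}
As $Q\to\infty$ we have $\log H=o(\log N)$, so \eqref{up} and \eqref{down} give the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{strips}]
The implication (i) $\Rightarrow$ (ii) is the part of \cite[Theorem~1.7]{CDMSS} recalled in the introduction. Assume (ii). For $p<q$ we have $\frac pq\phi(p)\le\phi(q)\le\phi(p)$. So $\phi$ is continuous, and it is either identically zero or positive everywhere. In the first case $\lambda=(n)$ works.

In the second case, let $(t_n)$ be a dense sequence in $(1,2)$. Lemma~\ref{corner}, with $t=t_n$ and $\varepsilon=1/n$, provides numbers $N_n$ and sets $A^{(n)}$. We choose the $N_n$ so large that the integers
\[
j_n=\Big\lfloor\frac{\log N_n}{t_n\phi(t_n)}\Big\rfloor
\]
are positive and strictly increasing. Let $\lambda$ be a frequency with blocks $A_{j_n}=A^{(n)}$. For $1\le r\le2$, \eqref{Sformula} gives
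\[
S_r(\lambda)=\limsup_{n\to\infty}\,t_n\phi(t_n)\min\Big\{\frac1{t_n},\frac1r\Big\}=\max_{1\le t\le2}\phi(t)\min\Big\{1,\frac tr\Big\}.
\]
By (ii), $\phi(t)\le\phi(r)$ for $t\ge r$, and $t\phi(t)\le r\phi(r)$ for $t\le r$. So the maximum is attained at $t=r$, and $S_r(\lambda)=\phi(r)$.
\end{proof}

\end{document}
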